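\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\let\epsilon\varepsilon
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Entry-exit and limit cycles on the torus]{The entry-exit function and Hilbert's sixteenth problem on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Arnold asked how many limit cycles the equation $dy/dx=F(x,y)$ can have on the torus when $F$ is a trigonometric polynomial with a given Newton polygon. We show that in general there is no bound. The equation $dy/dx=a_0(x)+a_1(x)\sin y+a_2(x)\sin 2y$, with $a_0$, $a_1$, $a_2$ of degree at most $359$, can have arbitrarily many hyperbolic limit cycles. The proof uses a chain of entry-exit passages to prescribe the return map. We also show that on every compact nonsingular algebraic surface of positive genus in $\R^3$, polynomial vector fields of some fixed degree have arbitrarily many limit cycles.
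\end{abstract}

\maketitle

\section{Introduction}

Consider the differential equation
\begin{equation}\label{arnold}
\frac{dy}{dx}=F(x,y)
\end{equation}
on the torus $\T^2=(\R/2\pi\Z)^2$, where $F$ is a real trigonometric polynomial. Following solutions once around in the $x$-direction defines a return map $P$, which is an analytic diffeomorphism of the circle. Closed orbits of \eqref{arnold} correspond to periodic orbits of $P$. If there are any, they all have the same period $q$ under $P$, and $P$ has rotation number $p/q$ modulo $1$ for some $p$ prime to $q$. An isolated closed orbit is a {\em limit cycle}. It is {\em hyperbolic} if $(P^q)'\ne1$ on it. By analyticity, each equation \eqref{arnold} has finitely many limit cycles.

Arnold \cite[Problem 1984-16]{arnold} asked how many limit cycles \eqref{arnold} can have when the Newton polygon of $F$, i.e., the convex hull of its frequencies, is given. The first thing to decide is whether this number is bounded. This is the analogue for the torus of the uniform boundedness question in Hilbert's sixteenth problem \cite{ilyashenko}.

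For planar polynomial vector fields, a bound that depends only on the degree $d$ is the main result of the recent preprint \cite{openai}; see \cite{hilbertarnold} for an application to generic families on the sphere. Lower bounds in the plane have been raised from order $d^2\log d$ \cite{cl} to order $d^{2.22}$ \cite{lqs} and then to order $d^4$ \cite{lundberg}. On the torus, two facts suggest that there should be a bound as well. If $F$ has degree one in $y$, then \eqref{arnold} is a Riccati equation for $\tan(y/2)$, so it has at most two limit cycles. For circle diffeomorphisms $y\mapsto y+T(y)$, with $T$ a trigonometric polynomial, Yakobson \cite{yakobson} bounded the number of isolated periodic orbits in terms of the degree of $T$, independently of the period.

Scalar equations with many limit cycles are also known. Lins Neto \cite{linsneto} found them among Abel equations. Schurov and Solodovnikov \cite{ss} found them among slow-fast systems on the torus, whose canard cycles were discovered by Guckenheimer and Ilyashenko \cite{gi}. In all the constructions that we know, however, more limit cycles require a higher degree, or else the data are not polynomial. We shall prove that one fixed degree suffices.

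\begin{thm}\label{th:main}
Let $p$ and $q\ge2$ be relatively prime integers. There are real trigonometric polynomials $a_0$, $a_1$, $a_2$ of degree at most $359$ such that the equation
\begin{equation}\label{main}
\frac{dy}{dx}=a_0(x)+a_1(x)\sin y+a_2(x)\sin 2y
\end{equation}
has rotation number $p/q$ modulo $1$ and at least $2q-3$ hyperbolic limit cycles.
\end{thm}

Hyperbolic limit cycles survive the addition of small terms to the equation. Hence we have

\begin{cor}\label{cor:newton}
For every Newton polygon that contains the rectangle $[-359,359]\times[-2,2]$, the number of limit cycles of \eqref{arnold} is unbounded.
\end{cor}

By the remark on Riccati equations, the degree $2$ in $y$ cannot be lowered. The phenomenon also spreads from the torus to any surface with a handle.

\begin{cor}\label{cor:genus}
Let $Q$ be a real polynomial on $\R^3$, and let $\Sigma$ be a compact component of $\{Q=0\}$ on which $\nabla Q\ne0$. If $\Sigma$ has positive genus, there is a number $d$ with the following property. For every $N$, some polynomial vector field of degree at most $d$ is tangent to $\Sigma$, and its restriction to $\Sigma$ has at least $N$ hyperbolic limit cycles.
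\end{cor}

Our main tool is the geometric description of the entry-exit function \cite{benoit} given by De Maesschalck and Schecter \cite{dms}. For a system $\dot x=\epsilon$, $\dot z=h(x,z)z$, they substitute $z=e^{-1/w}$ and blow up the line $w=\epsilon=0$ to a cylinder. The coordinate along the cylinder is $E=\epsilon/w=-\epsilon\log z$, and on the cylinder $dE/dx=-h(x,0)$. A solution that comes exponentially close to $z=0$ therefore keeps a record of where it entered, and it leaves when $E$ is back to $0$. They show that the exit point is a smooth function of the entry point and $\epsilon$, up to $\epsilon=0$. Thus even displacements of order $\epsilon$ are faithfully transmitted.

We use this record to store a point of the circle. Our solutions go back and forth between the circles $y=0$ and $y=\pi$. Each time they cross over, the stored point is raised to a power. While they wait near one of the circles, an exponentially small term in the equation applies a M\"obius map to it. In the limit, the return map is any prescribed composition of power maps and M\"obius maps. The degree of the equation depends on the number of factors, but not on the exponents. Chains of entry-exit passages between several invariant sets were studied by Hsu and Ruan \cite{hsuruan}. That compositions of translations and power maps arise as limits of return maps near canard cycles is due to Dumortier and Roussarie \cite{dr}. We need a version that holds on the whole circle and controls the degree, and we prove it directly.

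The second ingredient is a composition with a fixed number of factors and many periodic orbits. A Chebyshev polynomial of degree $K$ oscillates on one interval. Outside that interval it is given by a formula of fixed length, in which $K$ appears only as an exponent. We use this formula to perturb a rotation of order $q$ by a trigonometric polynomial of degree $q-1$, except on the short arc where the oscillations would occur. The values of the trigonometric polynomial along an orbit of the rotation add up to zero. Hence the $q-1$ points outside the arc together reproduce, with the opposite sign, the oscillations that were left out. Chebyshev polynomials have been used before to replicate limit cycles \cite{ekm}, at the price of multiplying the degree by $K$. Here $K$ affects the period instead. This cannot happen in the plane, where a closed orbit meets a transversal only once.

In Section \ref{sec:return} we construct the equation, find the limit of its return map, and prove Theorem \ref{th:main}, assuming the existence of the composition just described. That composition is constructed in Section \ref{sec:word}. Corollary \ref{cor:genus} is proved in Section \ref{sec:genus}.

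\begin{rem}
We have not tried to minimize the number $359$, and we do not decide what happens for small Newton polygons. In our examples both the period and the coefficients are large. We do not know whether the number of limit cycles is bounded when just one of these is kept bounded.
\end{rem}

\section{Entry-exit and the return map}\label{sec:return}

We regard $\R\cup\{\infty\}$ as a circle. By a {\em M\"obius map} we mean a map $\zeta\mapsto(a\zeta+b)/(c\zeta+d)$ with real coefficients and $ad-bc>0$. For $\lambda>0$ let
$$
S_\lambda(\zeta)=\operatorname{sign}(\zeta)\,|\zeta|^\lambda,\qquad S_\lambda(\infty)=\infty .
$$
A {\em word of length $\ell$} is a map
\begin{equation}\label{word}
W=M_\ell\circ S_{\lambda_\ell}\circ\cdots\circ M_1\circ S_{\lambda_1}\circ M_0,
\end{equation}
where the $M_i$ are M\"obius maps. Words are orientation-preserving homeomorphisms of the circle.

We shall use two elementary facts about such homeomorphisms. Composition is continuous with respect to uniform convergence. Also, by monotonicity, if a family of them converges pointwise on a dense set to another one, then it converges uniformly.

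\subsection{The slow-fast equation}\label{sec:equation}

Fix $n\ge1$, and let
$$
x_k=\frac{k\pi}{2n},\qquad I_k=\Big[x_k-\frac{\pi}{4n},\,x_k+\frac{\pi}{4n}\Big],\qquad k=0,\ldots,4n-1 .
$$
The intervals $I_k$ fill one period. The normalized Fej\'er kernel
$$
\Phi(x)=\left(\frac{\sin 2nx}{4n\sin(x/2)}\right)^2
$$
is a nonnegative trigonometric polynomial of degree $4n-1$. It equals $1$ at $x_0$ and $0$ at the other $x_k$, and $\sum_k\Phi(x-x_k)\equiv1$. Therefore $\sum_k c_k\Phi(x-x_k)$ takes the value $c_k$ at $x_k$, and it lies between $\min c_k$ and $\max c_k$ everywhere.

Let $\alpha$, $\beta$, $\gamma$ be three interpolating polynomials of this kind. We require that
\begin{align*}
&0<\alpha(x_k)\le1,\quad 0<\beta(x_k)\le 1&&\text{if }k\equiv0\pmod 4,\\
&\alpha(x_k)=\beta(x_k)=1&&\text{otherwise.}
\end{align*}
Then $0<\alpha\le1$ and $0<\beta\le1$ everywhere. The values $\gamma(x_k)$ are arbitrary. Set
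$$
A(x)=\alpha(x)\sin nx,\qquad B(x)=\beta(x)\sin nx,\qquad \kappa=\epsilon^{-1/2}e^{-1/\epsilon},
$$
and for small $\epsilon>0$ consider
\begin{equation}\label{eqy}
\frac{dy}{dx}=2\kappa\gamma+\frac{A'+B'}{2\epsilon}\sin y+\frac{A'-B'}{4\epsilon}\sin 2y .
\end{equation}
This equation has the form \eqref{main}, with coefficients of degree at most $5n-1$. In the coordinate $z=\tan(y/2)$ it reads
\begin{equation}\label{eqz}
\frac{dz}{dx}=\frac{z}{\epsilon}\,\frac{A'+B'z^2}{1+z^2}+\kappa\gamma\,(1+z^2).
\end{equation}

\subsection{Coordinates along the singular orbit}

Suppose for a moment that $\gamma=0$. Then the circles $z=0$ and $z=\infty$ are invariant, and we have the following picture.
\begin{itemize}
\item On an interval between consecutive zeros of $\sin nx$ where $\sin nx<0$, the integral of $A'$ vanishes. So the endpoints are related by the entry-exit function of the circle $z=0$. The orbit that joins them on the cylinder of \cite{dms} is $E=-A(x)$.
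\item Where $\sin nx>0$, the same holds for the circle $z=\infty$, and the orbit on its cylinder is $E=B(x)$.
\item At each zero of $\sin nx$, a fast orbit leads from the exit point on one circle to the entry point on the other.
\end{itemize}
These pieces form a closed singular orbit, along which $\epsilon\log|z|$ equals
$$
\Lambda(x)=\begin{cases}A(x)&\text{if }\sin nx\le0,\\ B(x)&\text{if }\sin nx\ge0.\end{cases}
$$

We now allow any $\gamma$. To see the solutions for which $\epsilon\log|z|$ differs from $\Lambda$ by order $\epsilon$, we define $\zeta\in\R\cup\{\infty\}$ by
\begin{equation}\label{zeta}
z=e^{\Lambda(x)/\epsilon}\zeta .
\end{equation}
The function $\Lambda$ is continuous, piecewise analytic, and $2\pi$-periodic. Equation \eqref{eqz} becomes
\begin{equation}\label{eqzeta}
\frac{d\zeta}{dx}=\frac{1}{\epsilon}\Theta\,\zeta+\kappa\gamma\,e^{-\Lambda/\epsilon}+\kappa\gamma\,e^{\Lambda/\epsilon}\zeta^2,
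\end{equation}
where, with $z$ given by \eqref{zeta},
\begin{equation}\label{Theta}
\Theta=\frac{(B'-A')z^2}{1+z^2}\ \text{ if }\Lambda<0,\qquad
\Theta=\frac{A'-B'}{1+z^2}\ \text{ if }\Lambda>0 .
\end{equation}
The form of \eqref{eqz}--\eqref{Theta} is preserved by the substitution
\begin{equation}\label{sym}
(z,\zeta,A,B,\Lambda,\gamma)\longmapsto(-1/z,\,-1/\zeta,\,-B,\,-A,\,-\Lambda,\,\gamma),
\end{equation}
which exchanges the two circles.

Let $P_k^\epsilon$ be the transition map from the left end of $I_k$ to the right end, in the coordinate $\zeta$. Since \eqref{eqy} is regular on the torus, $P_k^\epsilon$ is an orientation-preserving homeomorphism of the whole circle. The return map of \eqref{eqy} to the section $x=-\pi/(4n)$ is
\begin{equation}\label{return}
P_\epsilon=P^\epsilon_{4n-1}\circ\cdots\circ P^\epsilon_1\circ P^\epsilon_0 .
\end{equation}

\subsection{Passage by a turning point}

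Let $k$ be odd. On $I_k$ the function $\Lambda$ is analytic and bounded away from $0$. We have $|\Lambda(x)|\le|\sin nx|$ and $|\Lambda(x_k)|=1$. So the maximum of $|\Lambda|$ on $I_k$ is attained only at $x_k$, and $|\Lambda''(x_k)|\ge n^2$. Let
\begin{equation}\label{tk}
t_k=\gamma(x_k)\sqrt{\frac{2\pi}{|\Lambda''(x_k)|}} .
\end{equation}

\begin{prop}\label{prop:turn}
As $\epsilon\to0$:
\begin{enumerate}
\item If $k\equiv3\pmod4$, then $P_k^\epsilon$ converges uniformly on the circle to $\zeta\mapsto\zeta+t_k$. Solutions of \eqref{eqzeta} that start in a given compact subset of $\R$ are uniformly bounded on $I_k$.
\item If $k\equiv1\pmod4$, then $P_k^\epsilon$ converges uniformly on the circle to $\zeta\mapsto\zeta/(1-t_k\zeta)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k\equiv3\pmod 4$, so that $\Lambda\le-c<0$ on $I_k$. The middle term of \eqref{eqzeta} is $\epsilon^{-1/2}\gamma e^{-(1+\Lambda)/\epsilon}$, which does not depend on $\zeta$. By Laplace's method, its integral over $I_k$ tends to $t_k$, and the integral of its absolute value stays below some constant $r'$.

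Consider a solution that starts with $|\zeta|\le r$. As long as $|\zeta|\le r+r'+1$, the first term of \eqref{eqzeta} is $\mathcal O(\epsilon^{-1}e^{-2c/\epsilon})$ by \eqref{Theta}, and the last term is $\mathcal O(\kappa)$. Both bounds tend to $0$. Hence for small $\epsilon$ the solution never reaches $|\zeta|=r+r'+1$, and its increment over $I_k$ tends to $t_k$. This gives pointwise convergence on $\R$, and (1) follows. Applying \eqref{sym}, we obtain (2).
\end{proof}

\subsection{Passage from one circle to the other}

Let $k$ be even. There is a constant $c>0$ such that
\begin{equation}\label{even}
c|x-x_k|\le|\Lambda(x)|\le 1/\sqrt2\qquad\text{on }I_k .
\end{equation}

\begin{prop}\label{prop:cross}
As $\epsilon\to0$:
\begin{enumerate}
\item If $k\equiv0\pmod4$, then $P_k^\epsilon$ converges uniformly on the circle to $\lambda^{(\lambda-1)/2}S_\lambda$, where $\lambda=\beta(x_k)/\alpha(x_k)$.
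\item If $k\equiv2\pmod4$, then $P_k^\epsilon$ converges uniformly on the circle to the identity.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k\equiv0\pmod 4$. The numbers $a=A'(x_k)=n\alpha(x_k)$ and $b=B'(x_k)=n\beta(x_k)$ are positive, and $\lambda=b/a$. Put $x=x_k+\epsilon s$, and write \eqref{eqzeta} as $d\zeta/ds=g_\epsilon(s,\zeta)$. We set $g_\epsilon=0$ when $x\notin I_k$.

Let $d\zeta/ds=g_0(s,\zeta)$ be the equation obtained from
\begin{equation}\label{layer}
\frac{dz}{ds}=z\,\frac{a+bz^2}{1+z^2}
\end{equation}
by putting $z=e^{as}\zeta$ for $s\le0$ and $z=e^{bs}\zeta$ for $s\ge0$. Along a nonzero solution of \eqref{layer}, $|z|$ increases from $0$ to $\infty$, and differentiation shows that
$$
|z|\,(a+bz^2)^{(a-b)/(2b)}e^{-as}
$$
is constant. Hence $\zeta$ has finite nonzero limits $\zeta_\pm$ as $s\to\pm\infty$. They have the same sign, and
$$
|\zeta_-|\,a^{(a-b)/(2b)}=|\zeta_+|^{a/b}\,b^{(a-b)/(2b)} .
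$$
That is, $\zeta_+=\lambda^{(\lambda-1)/2}S_\lambda(\zeta_-)$. Translating solutions of \eqref{layer} in $s$, we see that every $\zeta_-\in\R\setminus\{0\}$ occurs.

Fix $\zeta_-\in\R\setminus\{0\}$, and let $\zeta_0(s)$ be the corresponding solution. Let $\mathcal K\subset\R\setminus\{0\}$ be a compact interval whose interior contains the closure of the range of $\zeta_0$. We claim that
$$
r_\epsilon=\int_{-\infty}^{\infty}\sup_{\zeta\in\mathcal K}|g_\epsilon(s,\zeta)-g_0(s,\zeta)|\,ds\to0 .
$$
By \eqref{even}, the last two terms of \eqref{eqzeta} contribute $\mathcal O(\kappa e^{1/(\sqrt2\,\epsilon)})$, which tends to $0$. The rest of $g_\epsilon$ is $\Theta\zeta$. For fixed $s<0$ we have $\Lambda/\epsilon\to as$, and for fixed $s>0$ we have $\Lambda/\epsilon\to bs$. So for each $s\neq0$, $\Theta\zeta$ tends to $g_0$ uniformly on $\mathcal K$. By \eqref{Theta} and \eqref{even}, $\Theta\zeta=\mathcal O(e^{-2c|s|})$ on $\mathcal K$, uniformly in $\epsilon$. The claim follows by dominated convergence.

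The function $m(s)=\sup_{\mathcal K}|\partial g_0/\partial\zeta|$ also decays exponentially. Let $\zeta_\epsilon$ be the solution of $d\zeta/ds=g_\epsilon$ that equals $\zeta_-$ for large negative $s$. As long as $\zeta_\epsilon\in\mathcal K$, Gronwall's inequality gives
$$
|\zeta_\epsilon(s)-\zeta_0(s)|\le r_\epsilon\exp\int_{-\infty}^\infty m(\sigma)\,d\sigma .
$$
So for small $\epsilon$ the solution stays in $\mathcal K$, and $P_k^\epsilon(\zeta_-)\to\zeta_+$. This proves (1). If $k\equiv2\pmod4$, the same argument applies after the substitution \eqref{sym}, with $a=b=n$. This proves (2).
\end{proof}

\subsection{Prescribing the return map}

\begin{prop}\label{prop:realize}
Let $W$ be the word \eqref{word}, with $\ell\ge1$, and let $n=2\ell$. Then $\alpha$, $\beta$, $\gamma$ can be chosen so that $M_0^{-1}\circ P_\epsilon\circ M_0\to W$ uniformly as $\epsilon\to0$.
\end{prop}

\begin{proof}
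Write $T_t(\zeta)=\zeta+t$ and $T^*_t(\zeta)=\zeta/(1-t\zeta)$. If $ad-bc=1$ and $c\ne0$, then
$$
\begin{pmatrix}a&b\\c&d\end{pmatrix}=
\begin{pmatrix}1&(a-1)/c\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\c&1\end{pmatrix}
\begin{pmatrix}1&(d-1)/c\\0&1\end{pmatrix}.
$$
If $c=0$, composing on the right with $T^*_1$ makes the lower left entry nonzero. Hence every M\"obius map has the form $T_{\tau_4}\circ T^*_{\tau_3}\circ T_{\tau_2}\circ T^*_{\tau_1}$.

For $i=1,\ldots,\ell$ and $k=8(i-1)$, let
$$
\alpha(x_k)=\frac{1}{1+\lambda_i},\qquad \beta(x_k)=\frac{\lambda_i}{1+\lambda_i}.
$$
At all other nodes let $\alpha=\beta=1$. This fixes $\Lambda$. By Propositions \ref{prop:turn} and \ref{prop:cross}, for $k=8(i-1)$ we have
$$
P^\epsilon_{k+7}\circ\cdots\circ P^\epsilon_{k}\to
T_{t_{k+7}}\circ T^*_{t_{k+5}}\circ T_{t_{k+3}}\circ T^*_{t_{k+1}}\circ\big(\lambda_i^{(\lambda_i-1)/2}S_{\lambda_i}\big).
$$
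By \eqref{tk}, the choice of $\gamma$ allows us to give the numbers $t_j$, $j$ odd, any values. We choose them so that this limit is $M_i\circ S_{\lambda_i}$ for $i<\ell$, and $M_0\circ M_\ell\circ S_{\lambda_\ell}$ for $i=\ell$. Then \eqref{return} gives $P_\epsilon\to M_0\circ W\circ M_0^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{sec:proof}

We write points of the circle as $\tan\theta$, with $\theta\in\R/\pi\Z$, and we measure distances in $\theta$. The rotation $R(\theta)=\theta+\pi p/q$ is a M\"obius map of order $q$. Let
$$
\theta_*=\frac{\pi}{4q},\qquad J=(-\theta_*,\theta_*).
$$
The next result will be proved in Section \ref{sec:word}.

\begin{prop}\label{prop:word}
There are disjoint compact intervals $L_1,\ldots,L_{2q-3}$ in $J$ and a word $W$ of length $36$ such that:
\begin{enumerate}
\item For $1\le j\le q$, the uniform distance from $W^j$ to $R^j$ is less than $\theta_*$.
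\item The displacement $W^q(\theta)-\theta$, taken in $J$, is positive at one endpoint of each $L_i$ and negative at the other.
\end{enumerate}
\end{prop}

We apply Proposition \ref{prop:realize} to this word. Then $n=72$, so the coefficients of \eqref{eqy} have degree at most $5n-1=359$. Properties (1) and (2) are open with respect to uniform convergence. We can therefore fix $\epsilon>0$ so small that they hold for $P=M_0^{-1}\circ P_\epsilon\circ M_0$, which is the return map of \eqref{eqy} in the coordinate $M_0^{-1}(\zeta)$. They continue to hold if we add a sufficiently small constant $\mu$ to the right-hand side of \eqref{eqy}.

By (1) and (2), $P^q$ has a fixed point in each $L_i$. By (1), for $0\le j<q$ the set $P^j(J)$ lies in the open arc of length $\pi/q$ centered at $j\pi p/q$. These $q$ arcs are disjoint. So each of the fixed points lies on an orbit of $P$ that has period exactly $q$, is ordered like an orbit of $R$, and meets $J$ only once. We thus have $2q-3$ distinct closed orbits, and the rotation number is $p/q$ modulo $1$.

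It remains to choose $\mu$. Let $\phi(y,\mu)\in\R$ be the value, after $x$ has increased by $2\pi q$, of the solution that starts on the section at $y\in\R$. The variational equation gives $\partial\phi/\partial\mu>0$. Hence $\phi(y,\mu)-y$ has no critical points as a function of two variables. By the parametric form of Sard's theorem, for almost every $\mu$, all points of $2\pi\Z$ are regular values of $y\mapsto\phi(y,\mu)-y$. For such $\mu$, every closed orbit of period $q$ is hyperbolic. This proves Theorem \ref{th:main}.

\section{A short word with many periodic orbits}\label{sec:word}

We now prove Proposition \ref{prop:word}. Throughout this section,
$$
K=q-1,\qquad \delta=\sin^2\theta_* .
$$

\subsection{A Chebyshev vector field}

Let $U_{K-1}$ be the Chebyshev polynomial of the second kind, so that $U_{K-1}(\cosh s)\sinh s=\sinh Ks$. Define
\begin{equation}\label{C}
C(v)=\frac{\delta}{2K}(u^2-1)\,U_{K-1}(u),\qquad u=\frac{2v}{\delta}-1 .
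\end{equation}
This polynomial has degree $K+1$. Its zeros are simple; they are $0$, $\delta$, and $K-1$ points of $(0,\delta)$. We first show that for $v>\delta$ the vector field $C(v)\,\partial/\partial v$ is linearized by a word whose length does not depend on $K$.

\begin{prop}\label{prop:linearize}
There is a word $\Psi$ of length $2$ that maps $[\delta,\infty)$ onto $[0,1)$, is an analytic diffeomorphism on $(\delta,\infty)$, and satisfies $\Psi(v)/\Psi'(v)=C(v)$ there.
\end{prop}

\begin{proof}
Let $\Psi$ be obtained by applying, in this order, the maps
$$
v\mapsto1-\frac{\delta}{v},\qquad S_{1/2},\qquad r\mapsto\frac{1+r}{1-r},\qquad S_K,\qquad \xi\mapsto\frac{\xi-1}{\xi+1}.
$$
If $v=\delta\cosh^2(s/2)$ with $s\ge0$, the successive values are
$$
\tanh^2(s/2),\qquad\tanh(s/2),\qquad e^s,\qquad e^{Ks},\qquad\tanh(Ks/2).
$$
We also have $u=\cosh s$ and $dv/ds=\frac\delta2\sinh s$. Therefore, for $s>0$,
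$$
\frac{\Psi(v)}{\Psi'(v)}=\frac{\sinh Ks}{K}\cdot\frac{\delta}{2}\sinh s=C(v).
$$
\end{proof}

We shall use $v=\sin^2\theta$, for which $dv/d\theta=\sin2\theta$. In the coordinate $\theta$, the vector fields $C(v)\,\partial/\partial v$ and $(C(v)-C(1)v)\,\partial/\partial v$ have the coefficients
\begin{equation}\label{fh}
f(\theta)=\frac{C(\sin^2\theta)}{\sin2\theta},\qquad
h(\theta)=\frac{C(\sin^2\theta)-C(1)\sin^2\theta}{\sin2\theta}.
\end{equation}
Both functions are odd and $\pi$-periodic.

\begin{prop}\label{prop:sum}
The function $f$ is analytic on $J$ and has $2q-3$ zeros there, all simple. The function $h$ is a trigonometric polynomial, and
\begin{equation}\label{sum}
\sum_{j=0}^{q-1}h(\theta+j\pi p/q)\equiv0 .
\end{equation}
\end{prop}

\begin{proof}
The simple zero of $C$ at $0$ gives $f$ a simple zero at $\theta=0$. Each of the $K-1$ zeros of $C$ in $(0,\delta)$ gives two simple zeros of $f$ in $J$. The total is $2K-1=2q-3$.

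The polynomial $C(v)-C(1)v$ vanishes at $0$ and $1$. So it equals $v(1-v)C_1(v)$, where $C_1$ has degree $K-1$. Since $v(1-v)=\frac14\sin^22\theta$, we obtain
$$
h(\theta)=\frac14\,\sin2\theta\;C_1\Big(\frac{1-\cos2\theta}{2}\Big).
$$
This is a linear combination of the functions $\sin2k\theta$ with $1\le k\le q-1$. For these $k$ we have $\sum_{j=0}^{q-1}e^{2\pi ijkp/q}=0$, which gives \eqref{sum}.
\end{proof}

For example, if $q=3$, then $C(v)=2\delta^{-2}v(v-\delta)(2v-\delta)$ and $4\delta^2h(\theta)=\sin4\theta-6(1-\delta)\sin2\theta$.

\subsection{Cutting off}

Let $\mathcal W_\ell$ be the set of homeomorphisms of the circle that are uniform limits of words of length $\ell$. The composition of a map in $\mathcal W_\ell$ with a map in $\mathcal W_m$ lies in $\mathcal W_{\ell+m}$. The inverse of a word is a word of the same length. Conjugation by $\zeta\mapsto-\zeta$ preserves $\mathcal W_\ell$.

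\begin{prop}\label{prop:pl}
An increasing piecewise affine homeomorphism of $\R$ with $m$ corners, extended by $\infty\mapsto\infty$, belongs to $\mathcal W_{2m}$.
\end{prop}

\begin{proof}
Fix $t\in\R$. For $\zeta\in\R\setminus\{0\}$ we have $|\zeta|^\lambda=1+\lambda\log|\zeta|+\mathcal O(\lambda^2)$ as $\lambda\to0$. Hence
$$
\lim_{\lambda\to0^+}S_{1/\lambda}\big(S_\lambda(\zeta)+\lambda t\big)=
\begin{cases}e^{t}\zeta&\text{if }\zeta>0,\\ e^{-t}\zeta&\text{if }\zeta<0.\end{cases}
$$
So the map on the right belongs to $\mathcal W_2$. Every map with one corner is obtained from one of these by composing with affine maps.

If $g$ has $m$ corners, let $g_1$ have a single corner, at one of the corners of $g$ and with the same ratio of slopes. Then $g\circ g_1^{-1}$ has $m-1$ corners, and we conclude by induction.
\end{proof}

For $0<c_1<c_2$, let $\chi_{c_1,c_2}$ be the continuous function that vanishes outside $[0,c_2]$, equals the identity on $[0,c_1]$, and is affine on $[c_1,c_2]$. By Proposition \ref{prop:pl}, $\id+\eta\chi_{c_1,c_2}\in\mathcal W_6$ for small $|\eta|$.

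Choose disjoint compact intervals $L_1,\ldots,L_{2q-3}\subset J$, each with one zero of $f$ in its interior. Then $f$ has opposite signs at the endpoints of each $L_i$, and no endpoint is $0$. Let $Z$ be the union of the orbits of these endpoints under $R$. If $\theta$ is an endpoint, then $0<|\theta|<\pi/(4q)$, so
\begin{equation}\label{samples}
0<\sin^2\theta<\delta,\qquad \delta<\sin^2R^j(\theta)<1\quad\text{for }0<j<q .
\end{equation}
Since $Z$ is finite, we can fix $v_1\in(\delta,1)$ such that $\sin^2\theta<v_1$ on $Z$.

Let
$$
V(\zeta)=\frac{S_2(\zeta)}{1+S_2(\zeta)} .
$$
This is a word of length $1$. It maps $[0,\infty]$ onto $[0,1]$, and $V(\tan\theta)=\sin^2\theta$ for $0\le\theta\le\pi/2$. For small $\eta$ define
\begin{equation}\label{G}
G^+_\eta=V^{-1}\circ\big(\id-\eta\,C(1)\chi_{v_1,1}\big)\circ\Psi^{-1}\circ\big(\id+\eta\,\chi_{\Psi(v_1),\Psi(1)}\big)\circ\Psi\circ V .
\end{equation}
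Since $1+6+2+6+2+1=18$, we have $G_\eta^+\in\mathcal W_{18}$. Both perturbations in \eqref{G} move only points with $0<v<1$. Therefore $G^+_\eta$ preserves the arc $0<\theta<\pi/2$ and is the identity outside it. In the coordinate $v$ on this arc, $G_\eta^+$ is given by
\begin{align}
v&\mapsto(1-\eta C(1))\,v&&\text{on }(0,\delta),\label{inside}\\
v&\mapsto(1-\eta C(1))\,\Psi^{-1}\big((1+\eta)\Psi(v)\big)&&\text{on }(\delta,v_1).\label{outside}
\end{align}
Formula \eqref{outside} holds on each compact subinterval once $\eta$ is small enough. By Proposition \ref{prop:linearize}, its right-hand side is $v+\eta(C(v)-C(1)v)+\mathcal O(\eta^2)$.

Finally, let $G^-_\eta(\zeta)=-G^+_\eta(-\zeta)$, which acts on the opposite arc, and let
$$
G_\eta=G^-_\eta\circ G^+_\eta,\qquad W_\eta=R\circ G_\eta .
$$
Then $W_\eta\in\mathcal W_{36}$, and $W_\eta\to R$ uniformly as $\eta\to0$.

\subsection{Summation along an orbit}

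By \eqref{samples}, \eqref{inside}, and \eqref{outside}, $G_\eta(\theta)$ is smooth in $(\theta,\eta)$ near each point of $Z\times\{0\}$. Using \eqref{fh} and the fact that $f$ and $h$ are odd, we find that near these points
$$
G_\eta(\theta)=\theta+\eta Y(\theta)+\mathcal O(\eta^2),\qquad
Y=\begin{cases}h-f&\text{in }J,\\ h&\text{outside }J.\end{cases}
$$
Let $\theta$ be an endpoint of some $L_i$. It is the only point of its orbit under $R$ that lies in $J$. Since $R$ is a translation in $\theta$ and $R^q=\id$, the chain rule and \eqref{sum} give
\begin{align*}
W_\eta^q(\theta)-\theta&=\eta\sum_{j=0}^{q-1}Y(\theta+j\pi p/q)+\mathcal O(\eta^2)\\
&=\eta\Big(\sum_{j=0}^{q-1}h(\theta+j\pi p/q)-f(\theta)\Big)+\mathcal O(\eta^2)
=-\eta f(\theta)+\mathcal O(\eta^2).
\end{align*}
Hence for small $\eta>0$ the map $W_\eta$ has properties (1) and (2) of Proposition \ref{prop:word}. These properties are open and $W_\eta\in\mathcal W_{36}$, so some word $W$ of length $36$ has them too. This proves Proposition \ref{prop:word}.

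\section{Surfaces of positive genus}\label{sec:genus}

To prove Corollary \ref{cor:genus}, we shall transfer the limit cycles of Theorem \ref{th:main} to a handle of $\Sigma$. For this they must avoid an open set that does not depend on $q$. With $n=72$, let
$$
\Omega=I_3\times[\pi/3,2\pi/3]\subset\T^2 .
$$

\begin{prop}\label{prop:avoid}
The equation in Theorem \ref{th:main} can be chosen so that at least $2q-4$ of its hyperbolic limit cycles are disjoint from $\Omega$.
\end{prop}

\begin{proof}
We use the notation of Section \ref{sec:proof}. The transition map from the section to the left end of $I_3$ is $H_\epsilon=P_2^\epsilon\circ P_1^\epsilon\circ P_0^\epsilon\circ M_0$. It converges uniformly to a homeomorphism $H$. The compact sets $\bigcup_{j=0}^{q-1}W^j(L_i)$, $i=1,\ldots,2q-3$, are disjoint, so at most one of them contains $H^{-1}(\infty)$.

Let $i$ be any other index. For small $\epsilon$, the map $H_\epsilon$ sends $\bigcup_{j=0}^{q-1}P^j(L_i)$ into a fixed compact subset of $\R$. By Proposition \ref{prop:turn}, $\zeta$ is uniformly bounded on $I_3$ along the corresponding solutions. Hence $z=e^{\Lambda/\epsilon}\zeta\to0$ uniformly there. So for small $\epsilon$, the solutions that start in $L_i$ miss $\Omega$ during their first $q$ turns. By compactness, this remains true for small $\mu$.
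\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:genus}]
Let $\Pi:\T^2\to\T^2$ be the covering $\Pi(x,y)=(2x,2y)$. Choose a small open round disc $\Delta\subset\Pi^{-1}(\Omega)$ and a smaller concentric open disc $\Delta'$. Since $\Sigma$ has positive genus, there are a compact subsurface $\Sigma_0\subset\Sigma$ and a diffeomorphism $(\phi_1,\phi_2):\Sigma_0\to\T^2\setminus\Delta'$.

By the Weierstrass theorem, there are complex-valued polynomials $g_1$ and $g_2$ on $\R^3$ that are as $C^1$-close on $\Sigma_0$ as we like to $e^{i\phi_1}$ and $e^{i\phi_2}$. We fix them so close that they do not vanish on $\Sigma_0$, the map $\psi=(\arg g_1,\arg g_2)$ embeds $\Sigma_0$ in $\T^2$, and the image of the interior of $\Sigma_0$ contains $\T^2\setminus\Delta$. None of these choices depends on $q$.

Under $\Pi\circ\psi$, the function $e^{ix}$ pulls back to $g_1^2/|g_1|^2$, and $dx$ pulls back to $2\operatorname{Im}(\bar g_1\,dg_1)/|g_1|^2$. The same holds for $y$ and $g_2$. Therefore, if $F$ is the right-hand side of the equation in Proposition \ref{prop:avoid}, then
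$$
\omega=|g_1|^{720}|g_2|^4\,(\Pi\circ\psi)^*(dy-F\,dx)
$$
is a real polynomial $1$-form on $\R^3$. Its degree is bounded independently of $q$.

Identify $\omega$ with a vector field, and let $X=\nabla Q\times\omega$. Then $X$ is a polynomial vector field of bounded degree. It is tangent to $\Sigma$, and $\omega(X)=0$. Moreover $X\ne0$ on $\Sigma_0$, because $\Pi\circ\psi$ restricts to a local diffeomorphism there. So $\Pi\circ\psi$ maps the orbits of $X$ in $\Sigma_0$ to solution curves of \eqref{main}.

Each limit cycle that misses $\Omega$ has a preimage under $\Pi$ that consists of closed curves in $\T^2\setminus\Delta$. It therefore yields at least one closed orbit of $X$. The return map of this orbit is locally conjugate to a nonzero power of the return map of the limit cycle, so the orbit is hyperbolic. Thus $X$ has at least $2q-4$ hyperbolic limit cycles on $\Sigma$, and $q$ is arbitrary.
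\end{proof}

\end{document}
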